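\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\gr}{\operatorname{gr}}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\begin{document}

\title[Very general abelian varieties]{The integral Hodge conjecture in codimension two for very general abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Engel, de Gaay Fortman and Schreieder (2025) showed that the integral Hodge conjecture fails for a very general principally polarized abelian variety of dimension $g\geq 4$. We compute its defect in codimension two for every polarization type $(d_1,\dots,d_g)$ with $g\ge4$: it is $\Z/2$ if $d_3/d_1$ is odd, and zero otherwise. In codimension $c$, with $2\le c\le g-1$, the conjecture fails as soon as $d_{c+1}/d_{c-1}$ is odd. The proof combines a rigidity theorem of Nori (1993), residues on semi-abelian degenerations, and a relation between seven real tori. It does not use the principally polarized case.
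\end{abstract}

\maketitle

Varieties are over $\C$ and cohomology is Betti cohomology. For mixed Hodge theory we refer to \cite{D} and \cite{Sa}. For $X$ smooth and projective, $Z^{2c}(X)$ denotes the group of integral Hodge classes of degree $2c$ modulo the classes of algebraic cycles.

Let $(A,\theta)$ be a polarized abelian variety of type $d_1\mid d_2\mid\dots\mid d_g$. The lattice $\Lambda=H_1(A,\Z)$ has a basis $a_1,b_1,\dots,a_g,b_g$ in which $\theta=\sum d_i\,a_i^*\wedge b_i^*$. The \emph{minimal class} of codimension $c$ is
$$
w_c=\frac{\theta^c}{c!\,d_1\cdots d_c}
=\sum_{i_1<\dots<i_c}\frac{d_{i_1}\cdots d_{i_c}}{d_1\cdots d_c}\;
a_{i_1}^*\wedge b_{i_1}^*\wedge\dots\wedge a_{i_c}^*\wedge b_{i_c}^* .
$$
It is integral and indivisible. If $(A,\theta)$ is very general, that is, outside a countable union of proper closed subsets of the moduli space of the given type, then $w_c$ generates the group of integral Hodge classes of degree $2c$ (Mattuck, see \cite[\S 17.4]{BL}).

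\section{Minimal classes in arbitrary codimension}

\begin{theo}\label{main}
Let $g\geq4$ and $2\leq c\leq g-1$. Assume that $d_{c+1}/d_{c-1}$ is odd. On a very general polarized abelian variety of type $(d_1,\dots,d_g)$, no odd multiple of $w_c$ is the class of an algebraic cycle.
\end{theo}

We need three lemmas. Put $m=2c-1$.

Call \emph{frame} an $m$-tuple $u=(u_1,\dots,u_m)$ of linearly independent elements of $\Lambda$ such that $\theta$ has rank $2c-4$ on their span $V\subset\Lambda_\Q$. The kernel $I(u)$ of $\theta|_V$ is then isotropic of dimension $3$. If $c=2$ we have $V=I(u)$, and if $c=g-1$ we have $V=I(u)^\perp$. Adding one vector to $V$ raises the rank of $\theta$ by at most $2$. Hence
\begin{equation}\label{rank}
\theta^{c-1}|_V=0,\qquad w_c(u_1,\dots,u_m,x)=0\quad\text{for all }x\in\Lambda_\R .
\end{equation}
For any $k$-tuple $u$ of elements of $\Lambda$ and any $a\in A=\Lambda_\R/\Lambda$, let $\tau_a(u)$ be the $k$-cycle
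$$(\R/\Z)^k\longrightarrow A,\qquad (s_i)\longmapsto a+\textstyle\sum s_iu_i .$$

Let $Y$ be an algebraic cycle of codimension $c$ on $A$, with class $\nu w_c$. Write $[2]$ for multiplication by $2$ on $A$, and set
$$\Sigma=|Y|\cup[2]^{-1}|Y|,\qquad U=A\setminus\Sigma,$$
$$\kappa=[2]^*[Y]-2^{m+1}[Y]\in H^{m+1}(A,U;\Z).$$
Since $\Sigma$ has codimension $c$, there is an exact sequence
\begin{equation}\label{loc}
0\to H^m(A,\Q)\to H^m(U,\Q)\xrightarrow{\ \delta\ }H^{m+1}(A,U;\Q)\to H^{m+1}(A,\Q).
\end{equation}
The image of $\kappa$ in the last group is zero, so $\kappa$ lies in the image of $\delta$.

\begin{lem}\label{seven}
Let $\zeta\in H^m(U,\Q)$ satisfy $\delta\zeta=\kappa$.

(a) For every frame $u$ there exists $a\in A$ such that $\tau_a(u)$ lies in $U$. The element
$$\rho(u)=2^{-m}\langle\zeta,\tau_a(u)\rangle\in\Q/\Z$$
does not depend on the choice of such an $a$. It depends on $\zeta$ only modulo $\theta^{c-1}H^1(A,\Q)$.

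(b) If $\nu$ and $d_{c+1}/d_{c-1}$ are odd, there is a frame $u$ with $\rho(u)\neq0$.
\end{lem}

\begin{proof}
The set $\Sigma$ has real codimension $m+1$, so almost every translate of a smooth $m$-cycle avoids it. This gives the existence of $a$. The last assertion of (a) follows from \eqref{rank}.

Let $\omega$ be the translation invariant form with class $\nu w_c$. Represent $[Y]\in H^{m+1}(A,A\setminus|Y|;\R)$ by a pair $(\omega,\eta)$, where $\eta$ is an $m$-form on $A\setminus|Y|$ with $d\eta=\omega$. For every smooth integral $(m+1)$-chain $N$ whose boundary avoids $|Y|$, we then have
\begin{equation}\label{int}
\int_N\omega-\int_{\partial N}\eta=\langle[Y],N\rangle\in\Z .
\end{equation}
The form $2^{m+1}\eta-[2]^*\eta$ on $U$ is closed, and \eqref{int} shows that $\delta$ sends its class to $\kappa$. Adding an invariant $m$-form $\beta$ to $\eta$ adds $2^m\beta$ to this form. By \eqref{loc} we may therefore choose $\eta$ so that
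\begin{equation}\label{norm}
\zeta=\bigl[\,2^{m+1}\eta-[2]^*\eta\,\bigr]\quad\text{in }H^m(U,\R).
\end{equation}

Write any smooth integral $m$-cycle as $M=M'+\partial N$ with $M'$ disjoint from $|Y|$, and put
$$\chi(M)=\int_{M'}\eta+\int_N\omega\ \in\R/\Z .$$
This is well defined by \eqref{int}, and $\chi(\partial N)=\int_N\omega$ for every $N$. Thus $\chi$ is a differential character in the sense of \cite{CS}.

Let $u$ be a frame. By \eqref{rank}, the form $\omega$ vanishes on any chain swept out by translating $\tau_0(u)$. So $\chi(\tau_a(u))$ is independent of $a$. If $\tau_a(u)$ lies in $U$, then $\tau_a(u)$ and $\tau_{2a}(u)$ both avoid $|Y|$. Moreover $[2]\circ\tau_a(u)$ covers $\tau_{2a}(u)$ with degree $2^m$. From \eqref{norm} we get
$$2^{-m}\langle\zeta,\tau_a(u)\rangle=2\int_{\tau_a(u)}\eta-\int_{\tau_{2a}(u)}\eta\equiv\chi(\tau_0(u))\pmod\Z .$$
This proves (a), together with the formula $\rho(u)=\chi(\tau_0(u))$.

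Let us prove (b). For $i=1,2,3$ set
$$\alpha_i=a_{c-2+i},\qquad\beta_i=\frac{d_{c+1}}{d_{c-2+i}}\,b_{c-2+i},$$
so that $\theta(\alpha_i,\beta_j)=d_{c+1}\delta_{ij}$. Let $p=(a_1,b_1,\dots,a_{c-2},b_{c-2})$; this tuple is empty if $c=2$. Let $T_\alpha\subset A$ be the real $3$-torus spanned by the $\alpha_i$. The group $H_2(T_\alpha,\Z)$ has the basis
$$e_1=\alpha_2\wedge\alpha_3,\qquad e_2=\alpha_3\wedge\alpha_1,\qquad e_3=\alpha_1\wedge\alpha_2 .$$
For $e\in H_2(T_\alpha,\Z)$ and $z\in\sum\Z\beta_i$, choose a cycle $\sigma_e$ in $T_\alpha$ with class $e$ and put
$$\varphi(e,z)=\chi\bigl(\tau_0(p)*\sigma_e*\tau_0(z)\bigr),$$
where $*$ denotes the image of the product of cycles under addition. The tuple $(p,\alpha_1,\alpha_2,\alpha_3)$ is a frame, so $\omega(p,\alpha_1,\alpha_2,\alpha_3,z)=0$. Hence $\varphi(e,z)$ does not depend on $\sigma_e$, and it is additive in $e$. The product of $\tau_0(p)*\sigma_e$ with the triangle with vertices $0,z,z+z'$ gives
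$$\varphi(e,z+z')=\varphi(e,z)+\varphi(e,z')+\tfrac12\,\omega(p,e,z,z').$$
The sign of the last term is irrelevant, since $\omega$ is integral. By the formula for $w_c$, the integer $\omega(p,e_i,\beta_j,\beta_k)$ is zero unless $i,j,k$ are distinct. In that case it equals
$$\pm\,\nu\,\frac{d_{c+1}^2}{d_{c-1}d_c},$$
which is odd.

For $n\in\{0,1\}^3$ put $e(n)=\sum n_ie_i$ and $z(n)=\sum n_i\beta_i$. A sum of three odd integers is odd, so
$$\varphi(e(n),z(n))=\sum_{i,j}n_in_j\,\varphi(e_i,\beta_j)+\tfrac12\,n_1n_2n_3 .$$
Each monomial $n_in_j$ omits one of the three variables. Therefore
\begin{equation}\label{half}
\sum_{n\in\{0,1\}^3,\ n\neq0}(-1)^{n_1+n_2+n_3}\,\varphi(e(n),z(n))=\tfrac12\quad\text{in }\R/\Z .
\end{equation}
For $n\ne0$ we have $e(n)=x\wedge y$, where $x,y$ is a basis of the lattice $\{\sum x_i\alpha_i:\sum n_ix_i=0\}$. The vectors $x,y,z(n)$ are independent. They are orthogonal to one another and to the members of $p$. Thus $u(n)=(p,x,y,z(n))$ is a frame, and $\rho(u(n))=\varphi(e(n),z(n))$. By \eqref{half}, one of these seven values is nonzero.
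\end{proof}

Let $\cM$ be the quotient of the Siegel space $\mathfrak H_g$ by the group of automorphisms of $(\Lambda,\theta)$ which are trivial modulo $3$. It is a smooth connected quasi-projective variety, and it carries a universal polarized abelian scheme. The next lemma is a form of a result of Nori \cite[\S7]{N}; see also \cite{F}. Its proof uses the infinitesimal method of Green and Voisin \cite{Gre}.

\begin{lem}\label{rigid}
Let $g\geq4$ and $c\in\{2,g-1\}$. Let $B$ be a connected variety, \'etale over $\cM$, and let $\pi:\cA\to B$ be the induced abelian scheme. Put
$$\cP=R^m\pi_*\Q\big/\theta^{c-1}R^1\pi_*\Q .$$
Then every extension $0\to\cP\to\cE\to\Q(-c)\to0$ of variations of mixed Hodge structure on $B$ splits.
\end{lem}

\begin{proof}
By the hard Lefschetz theorem, $\cP$ is the Tate twist by $2-c$ of the primitive part of $R^3\pi_*\Q$. Let $P=\bigoplus P^{k,3-k}$ be a complex fibre of this primitive part. Since $B$ is \'etale over $\cM$, the tangent space of $B$ is identified with the abelian subalgebra $\mathfrak n=\mathfrak{sp}_{2g}^{-1,1}$. The graded de Rham complex of $\cP$ then has as its fibre the standard complex $P\otimes\bigwedge^\bullet\mathfrak n^\vee$ which computes $H^\bullet(\mathfrak n,P)$.

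Let $\varepsilon_1,\dots,\varepsilon_g$ be the weights of $H^{0,1}$. The roots of $\mathfrak n$ are the $\varepsilon_i+\varepsilon_j$, and the only simple root among them is $2\varepsilon_g$. The representation $P$ is irreducible, with highest weight $\lambda=\varepsilon_1+\varepsilon_2+\varepsilon_3$. By Kostant's theorem \cite[Thm.~5.14]{K}, the groups $H^0(\mathfrak n,P)$ and $H^1(\mathfrak n,P)$ are irreducible $\mathrm{GL}_g$-modules, with highest weights
$$\lambda\qquad\text{and}\qquad\lambda-2(\lambda_g+1)\varepsilon_g .$$
Here the coefficient $\lambda_g$ of $\varepsilon_g$ is zero, because $g\geq4$. The centre of $\mathrm{GL}_g$ thus acts on these two modules with weights $3$ and $1$. It acts on $P^{k,3-k}\otimes\bigwedge^j\mathfrak n^\vee$ with weight $3-2k-2j$. So the cohomology in degrees $0$ and $1$ is concentrated in the terms with $k=0$.

It follows that for every $i\geq c$ the sequence of holomorphic bundles
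$$0\to\gr_F^i\cP\to\gr_F^{i-1}\cP\otimes\Omega^1_B\to\gr_F^{i-2}\cP\otimes\Omega^2_B$$
is exact: its terms of degree $0$ and $1$ have $k=i-c+2$ and $k=i-c+1$. Hence the sequence of sheaves
$$0\to F^c\cP\xrightarrow{\nabla}F^{c-1}\cP\otimes\Omega^1_B\xrightarrow{\nabla}F^{c-2}\cP\otimes\Omega^2_B$$
is exact.

Locally, lift the generator of $\Q(-c)$ to a holomorphic section $s$ of $F^c\cE$. Then $\nabla s$ is a closed section of $F^{c-1}\cP\otimes\Omega^1_B$. So there is exactly one way to correct $s$ to a flat lift in $F^c\cE$. These flat lifts glue to a global section of the local system $\cE_\C$. The monodromy group of $\cA/B$ has finite index in $\mathrm{Sp}(\Lambda,\theta)$, so $\cP_\C$ has no invariants. The invariant lift is therefore unique, hence rational. It lies in $F^c$, so it defines the splitting.
\end{proof}

\begin{lem}\label{residue}
Let $G$ be an extension of an abelian variety $J$ of dimension $c-2$ by an algebraic torus $T$ of dimension $3$. Let $D\subset G$ be a closed subset of dimension at most $1$. Then the maximal compact subgroup of $G$, which has real dimension $m$, has a translate $M$ contained in $G\setminus D$ such that
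$$\langle x,M\rangle=0\qquad\text{for all }x\in W_{2c}H^m(G\setminus D,\Q).$$
\end{lem}

\begin{proof}
Each of the finitely many branches at infinity of $D$ gives an element of $G(\C((s)))/G(\C[[s]])$, which is the cocharacter lattice of $T$. Choose a smooth projective toric compactification $\overline T$ whose fan has a ray through each of these cocharacters. Put $\overline G=G\times^T\overline T$. The closure $\overline D$ meets the boundary of $\overline G$ only at smooth points of that boundary.

A fixed point of $\overline T$ gives a section $R\simeq J$ of $\overline G\to J$ which is disjoint from $\overline D$. It is the transverse intersection of three boundary divisors. It has a neighbourhood $L_1\oplus L_2\oplus L_3$, with $L_i\in\operatorname{Pic}^0(J)$, in which $G$ is the set where all three coordinates $s_i$ are nonzero. Give the $L_i$ flat hermitian metrics. The translates of the maximal compact subgroup of $G$ are then the sets
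$$M=\{\|s_1\|=r_1,\ \|s_2\|=r_2,\ \|s_3\|=r_3\},\qquad r_i>0 .$$
For small $r_i$, the set $M$ avoids $D$ and is the triple tube around $R$.

By blowing up away from $R$, we turn $\overline G$ into a normal crossing compactification of $G\setminus D$. Up to a nonzero constant, pairing with $M$ is the triple residue along $R$ followed by integration over $R$. By \cite[\S3.2]{D}, this is a morphism of mixed Hodge structures
$$H^m(G\setminus D,\Q)\longrightarrow H^{2c-4}(R,\Q)(-3)=\Q(-c-1).$$
The target is pure of weight $2c+2$, so this morphism vanishes on $W_{2c}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix an odd integer $\nu$. Since the components of the relative Hilbert scheme are proper and countable in number, the locus in $\cM$ where $\nu w_c$ is algebraic is a countable union of closed subsets. It is enough to show that this locus is not all of $\cM$. Suppose that it is.

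\medskip\noindent\emph{Reduction to $c\in\{2,g-1\}$.}
Assume $2<c<g-1$. Let $A'$ be any polarized abelian variety of type $(d_{c-1},\dots,d_g)$; its dimension is at least $4$. Consider $E_1\times\dots\times E_{c-2}\times A'$, where $E_i$ is an elliptic curve with a polarization of degree $d_i$. The push-forward of $w_c$ to $A'$ is the class $w_2$ of $A'$. So $\nu w_2$ is algebraic on every such $A'$, which contradicts the case $c=2$ of the theorem. From now on $c\in\{2,g-1\}$.

\medskip\noindent\emph{The invariant $\rho$ is locally constant.}
There exist a connected variety $B$, \'etale over $\cM$, and a cycle on $\cA/B$ whose components are flat over $B$ and whose fibres $Y_t$ have class $\nu w_c$. Define $\Sigma_t$, $U_t$ and $\kappa_t$ as above, and let $\Sigma\subset\cA$ be the union of the $\Sigma_t$. After shrinking $B$, we may assume that $(\cA,\Sigma)\to B$ is topologically locally trivial and that the sequences \eqref{loc} form a sequence of admissible variations of mixed Hodge structure.

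The classes $\kappa_t$ define a morphism from $\Q(-c)$ to the image of $\delta$. Pulling back \eqref{loc} along it gives an extension $\widetilde\cE$ of $\Q(-c)$ by $R^m\pi_*\Q$. Let $\cE$ be its quotient by $\theta^{c-1}R^1\pi_*\Q$. Lemma \ref{rigid} provides a splitting
$$\sigma:\Q(-c)\longrightarrow\cE .$$
At each point $t$, this splitting gives a class $\zeta_t\in H^m(U_t,\Q)$ with $\delta\zeta_t=\kappa_t$, well defined modulo $\theta^{c-1}H^1(A_t,\Q)$. By Lemma \ref{seven}(a) we obtain a function $\rho_t$ on the frames of $A_t$.

Locally on $B$ we can choose the $\zeta_t$ to be flat. A torus $\tau_a(u)$ contained in $U_t$ moves to such a torus in all nearby fibres. Therefore $\rho_t(u)$ does not change under parallel transport of $u$.

Fix $b\in B$ and a frame $u$ of $A_b$, and write $I=I(u)$. We shall show that $\rho_b(u)=0$. As $u$ is arbitrary, this will contradict Lemma \ref{seven}(b).

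\medskip\noindent\emph{A degeneration with vanishing cycles $I$.}
Let $\Gamma\subset\mathrm{Sp}(\Lambda,\theta)$ be the monodromy group of $\cA/B$. It has finite index, and $B\to\Gamma\backslash\mathfrak H_g$ is \'etale. The strata of the Satake compactification of $\Gamma\backslash\mathfrak H_g$ are indexed by the $\Gamma$-orbits of isotropic subspaces of $\Lambda_\Q$. Choose a point in the stratum of $I$, and an irreducible curve through it which meets the image of $B$. Lifting this curve, we find a smooth pointed curve $(C,0)$ and a morphism $C\setminus0\to B$ whose limit at $0$ is the chosen point.

The local monodromy at $0$ is quasi-unipotent and trivial modulo $3$, hence unipotent. Let $N$ be its logarithm. By the nilpotent orbit theorem \cite{Sch}, the limit point lies in the stratum of $\operatorname{Im}N$. So, for a suitable path in $B$ from $b$ to the image of a point near $0$, we have
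$$\operatorname{Im}N=I,\qquad\ker N=I^\perp .$$
We transport $u$ along this path.

By \cite[Exp.~IX]{SGA7}, the pull-back of $\cA$ extends to a semi-abelian scheme $\cG\to C$. Over a small disc around $0$, it is the quotient of its Lie algebra by the direct image of the period lattice. If $T$ is the maximal torus of the special fibre $\cG_0$, then
$$H_1(T,\Z)=\Lambda\cap I,\qquad H_1(\cG_0,\Z)=\Lambda\cap I^\perp .$$
Put $G=T$ if $c=2$, and $G=\cG_0$ if $c=g-1$. In both cases $G$ is as in Lemma \ref{residue}, and $u$ is a basis of $H_1(G,\Q)$. The tori $\tau_0(u)$ extend continuously to $t=0$. There they give a finite covering of the maximal compact subgroup of $G$.

Let $\overline\Sigma$ be the closure in $\cG$ of the pull-back of $\Sigma$, and put $U_0=\cG_0\setminus\overline\Sigma_0$. We have $\dim\overline\Sigma_0\leq g-c$ and $\dim\cG_0/G=g-c-1$. So a general coset of $G$ meets $\overline\Sigma_0$ in dimension at most $1$. Apply Lemma \ref{residue} to this coset. We find $a(0)\in\cG_0$ such that $M_0=\tau_{a(0)}(u)$ lies in $U_0$ and
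\begin{equation}\label{orth}
\langle x,M_0\rangle=0\qquad\text{for all }x\in W_{2c}H^m(U_0,\Q).
\end{equation}
Extend $a(0)$ to a local holomorphic section $a(t)$ of $\cG$. By compactness, $M_t=\tau_{a(t)}(u)$ lies in $U_t$ for small $t$.

\medskip\noindent\emph{Comparison of weights.}
Let $f:\cG\setminus\overline\Sigma\to C$ be the projection, which is smooth. Let $\psi$ be the nearby cycle functor for a local coordinate at $0$. We use two facts from \cite{Sa}. First, $\psi$ is an exact functor from admissible variations on $C\setminus0$ to mixed Hodge structures, and it sends the constant variation $\Q(-c)$ to $\Q(-c)$. Second, the natural map
$$\mathrm{sp}:\psi R^mf_*\Q\longrightarrow H^m(U_0,\psi\Q)=H^m(U_0,\Q)$$
is a morphism of mixed Hodge structures. Indeed, write $f=\bar f\circ j$ with $\bar f$ proper and $j$ an open immersion. The functor $\psi$ commutes with $R\bar f_*$, and $\mathrm{sp}$ is the restriction map for the complex of mixed Hodge modules $\psi Rj_*\Q$ and the open subset $U_0$.

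The vector space $\psi R^mf_*\Q$ is identified with $H^m(U_t,\Q)$ for a small $t\neq0$. Since the $M_t$ form a continuous family of compact cycles, we have
$$\langle x,M_t\rangle=\langle\mathrm{sp}(x),M_0\rangle .$$
The image of $\psi\sigma:\Q(-c)\to\psi\cE$ lies in $W_{2c}$, and the surjection $\psi\widetilde\cE\to\psi\cE$ is strict. We may thus choose the representative $\zeta_t$ in $W_{2c}\,\psi R^mf_*\Q$. Then \eqref{orth} gives $\langle\zeta_t,M_t\rangle=0$. Hence $\rho_b(u)=\rho_t(u)=0$, as required.
\end{proof}

\section{Cycles of codimension 2 and the defect of the integral Hodge conjecture}

\begin{theo}\label{codim2}
Let $(A,\theta)$ be a polarized abelian variety of type $(d_1,\dots,d_g)$, with $g\geq4$.

(a) The class $2w_2$ is algebraic.

(b) If $d_3/d_1$ is even, the class $w_2$ is algebraic.

(c) If $(A,\theta)$ is very general, then $Z^4(A)\simeq\Z/2$ if $d_3/d_1$ is odd, and $Z^4(A)=0$ if $d_3/d_1$ is even.
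\end{theo}

\begin{proof}
Dividing $\theta$ by $d_1$ does not change $w_2$. We may thus assume $d_1=1$, so that $\theta^2=2d_2w_2$.

We use semi-homogeneous bundles, as in \cite{Mu}. For $n\geq1$, let $\Lambda'\subset\Lambda$ be generated by the vectors $\frac{n}{\gcd(n,d_i)}a_i$ and $b_i$. It defines an isogeny $q:A'\to A$ of degree
$$r=\prod_i\frac n{\gcd(n,d_i)} .$$
The class $q^*\theta/n$ is integral and of type $(1,1)$, so it is the class of a line bundle $L$. By the Riemann--Roch theorem, the vector bundle $E_n=q_*L$ has Chern character $r\exp(\theta/n)$. As $H^4(A,\Z)$ is torsion free,
$$c_2(E_n)=\frac{r(r-1)}{2n^2}\,\theta^2=\frac{r(r-1)\,d_2}{n^2}\,w_2 .$$

For $n=d_2$ we have $r=d_2$ and $c_2(E_n)=(d_2-1)w_2$. Hence $2w_2=\theta^2-2c_2(E_n)$, which proves (a).

If $d_2$ is even, the same bundle gives an odd multiple of $w_2$. If $d_2$ is odd and $d_3$ is even, take $n=2$. Then $r=4$ and $c_2(E_2)=3d_2w_2$ is again an odd multiple of $w_2$. Together with (a), this proves (b).

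For very general $(A,\theta)$ the group $Z^4(A)$ is generated by $w_2$. So (c) follows from (a), (b) and Theorem \ref{main} with $c=2$.
\end{proof}

For any smooth projective $X$, Colliot-Th\'el\`ene and Voisin \cite[Thm.~3.7]{CTV} identify the torsion subgroup of $Z^4(X)$ with the quotient of the unramified cohomology group $H^3_{nr}(X,\Q/\Z)$ by its maximal divisible subgroup. For very general $(A,\theta)$ of dimension at least $4$, the group $H^3_{nr}(A,\Q/\Z)$ is therefore divisible exactly when $d_3/d_1$ is even.

For the type $(1,1,1,d)$ one has $\theta^2=2w_2$. For any type, the degree of $\theta\cdot w_{g-1}$ is $g\,d_g$. In dimension $4$, Theorem \ref{main} thus gives:

\begin{cor}\label{four}
Let $d\geq1$.

(a) On a very general abelian fourfold of type $(1,1,1,d)$, the class of every surface is an integral multiple of $\theta^2$, although $\theta^2/2$ is an integral Hodge class.

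(b) On a very general abelian fourfold of type $(1,d,d,d)$, the degree of every curve is divisible by $8d$, although there is an integral Hodge class in $H^6$ of degree $4d$. \qed
\end{cor}

\begin{rema}
For principal polarizations, Theorem \ref{main} is due to Engel, de Gaay Fortman and Schreieder \cite{EGFS}. Their proof uses degenerations in several variables and the theory of regular matroids. By specialization to products and by isogenies of odd degree, their theorem gives Theorem \ref{main} when $d_{c-1},d_c,d_{c+1}$ belong to a string of \emph{four} consecutive $d_i$ with the same $2$-adic valuation. The cases with a string of only three, such as Corollary \ref{four} for even $d$, appear to be new. They are needed for the classification in Theorem \ref{codim2}(c).
\end{rema}

\begin{rema}
The hypothesis $g\geq4$ enters through the equality $\lambda_g=0$ in Lemma \ref{rigid}. It cannot be dropped, since abelian threefolds satisfy the integral Hodge conjecture \cite{Gra}. For $g=3$, the normal function of the Ceresa cycle gives a nonsplit extension.

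Detecting a cohomology class by a residue, after degenerating an elliptic curve to the multiplicative group, is a technique of Gabber \cite{Ga}. It is applied to the integral Hodge conjecture in \cite{CT}; see also \cite{BO}. Lemma \ref{residue} uses a residue of this kind in toric rank $3$.
\end{rema}

\begin{rema}
For $c\geq3$, Theorem \ref{main} gives only a sufficient condition for the failure of the conjecture, and we have not determined $Z^{2c}(A)$. Because Lemma \ref{rigid} concerns families, the argument also gives no example defined over a number field.
\end{rema}

\end{document}
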